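\documentclass[a4paper,english]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ball}{\mathbf{B}}
\newcommand{\ldim}{\underline{\dim}_M}

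\title{Hausdorff dimension of subgroups and product sets\\ in semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the Hausdorff dimension of a dense Borel subgroup of a connected semisimple Lie group is the dimension of an ideal of the Lie algebra, and that all other connected Lie groups have dense Borel subgroups of fractional dimension. The proof gives a growth estimate for product sets, with constants that depend only on the group.
\end{abstract}

\section{Introduction}

For a connected real Lie group $G$, let $\cD(G)$ be the set of dimensions of the ideals of its Lie algebra. Hausdorff dimension is taken with respect to a Riemannian metric. We work with analytic (Suslin) sets, a class that contains the Borel sets and is closed under products. Our first result is the following.

\begin{theorem}\label{subgroups}
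Let $G$ be a connected real Lie group.
\begin{enumerate}
\item If $G$ is semisimple, the Hausdorff dimension of every dense analytic subgroup, or sub-semigroup, of $G$ belongs to $\cD(G)$.
\item If $G$ is not semisimple, then for every $\alpha\in(0,1)$ it has a dense $\sigma$-compact subgroup of Hausdorff dimension $\alpha$.
\end{enumerate}
\end{theorem}

Every value in $\cD(G)$ occurs, for the product of a connected normal Lie subgroup with a countable dense subgroup.

Questions of this kind go back to Erd\H{o}s and Volkmann \cite{ev}, whose problem on subrings of $\R$ was solved by Edgar and Miller \cite{em} and by Bourgain \cite{bourgain}. When $G$ is simple, $\cD(G)=\{0,\dim G\}$ and the first assertion is the theorem of de Saxcé \cite{saxce}, preceded by the case of $SU(2)$ in \cite{ls}. The semisimple case is not a formal consequence of it, because the Hausdorff dimension of a set is not controlled by those of its projections. Subgroups of fractional dimension in nilpotent and solvable groups were constructed in \cite{saxcenil}.

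The quantitative theorem of \cite{saxce} states that $\dim_HA^k\geq\dim_HA+\epsilon$ for a topologically generating Borel set $A$ of intermediate dimension, lying close to the identity in a simple group. There, $\epsilon$ depends on $\dim_HA$ in an unspecified way. We derive the first part of Theorem~\ref{subgroups} from an estimate in which this dependence is linear, and $A$ may lie anywhere in $G$.

\begin{theorem}\label{growth}
Let $G$ be a connected semisimple real Lie group. There are an integer $k$ and a number $\epsilon>0$, depending only on $G$, such that every analytic set $A$ generating a dense subgroup of $G$ satisfies
$$\dim_HA^k\geq\dim_HA+\epsilon\,\dist\bigl(\dim_HA,\cD(G)\bigr).$$
\end{theorem}

For simple groups, this gives an analog of the product theorem in finite simple groups of Lie type, due to Helfgott \cite{helfgott}, Breuillard, Green and Tao \cite{bgt}, and Pyber and Szabó \cite{ps}.

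\begin{corollary}\label{doubling}
Let $G$ be a connected simple real Lie group. There is an integer $k$ such that for every analytic set $A$ generating a dense subgroup, either $\dim_HA^k\geq2\dim_HA$ or $A^k$ has nonempty interior.
\end{corollary}

He and de Saxcé \cite[\S1.3]{hs} suggested that the results of \cite{saxce} should extend to perfect groups, that is, groups whose Lie algebra satisfies $[\g,\g]=\g$. By Theorem~\ref{subgroups}, an additional assumption is needed. With the natural one, we obtain a polynomial bound.

\begin{theorem}\label{perfect}
Let $G$ be a connected perfect real Lie group. There is a constant $C$ with the following property. Let $\sigma\in(0,1]$, and let $A$ be an analytic set generating a dense subgroup, whose image in each simple quotient of $G$ has Hausdorff dimension at least $\sigma$. Then $A^n$ has nonempty interior for all $n\geq C\sigma^{-C}$.
\end{theorem}

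If the Hausdorff and upper Minkowski dimensions of $A$ both equal $\sigma$, then $\dim_HA^n\leq n\sigma$. So the gain in Theorem~\ref{growth} has the right order as $\dim_HA\to0$, and the bound in Theorem~\ref{perfect} is optimal up to the value of $C$. We do not know whether $n=O(1/\sigma)$ suffices.

In finite simple groups, three factors are enough to see growth, so one would like to take $k=3$ in Theorem~\ref{growth}. This is possible for the lower Minkowski dimension $\ldim$. For Hausdorff dimension it is not, and $k$ must even depend on $G$.

\begin{theorem}\label{triple}
\begin{enumerate}
\item Let $G$ be connected and semisimple. There is $\epsilon>0$ such that every bounded set $A$ generating a dense subgroup satisfies $\ldim A^3\geq\ldim A+\epsilon\dist(\ldim A,\cD(G))$.
\item For $n\geq3$ and $\alpha\in(0,1)$, there is a compact set $A$ generating a dense subgroup of $SL(n,\R)$ such that $\dim_HA^n=\dim_HA=\alpha$.
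\end{enumerate}
\end{theorem}

\paragraph{}
As in \cite{bourgain,saxce}, we argue at a small scale $\delta$: a failure of growth produces an approximate subgroup, which has to be ruled out. We use the product theorem of He and de Saxcé \cite{hs}, which extends \cite{bg,saxceproduct}, and a theorem of Benoist and de Saxcé \cite{bs} on convolutions, but only with parameters that depend on $G$ alone. Uniformity comes from a separate statement: roughly, $n$ points separated at scale $\rho$ generate $n^{m^2}$ points separated at scale $\rho^{O(m)}$, however small $n$ is compared with $1/\rho$. The gain is quadratic in $m$, whereas the losses in the rest of the proof are linear in $m$. To return to Hausdorff dimension, we follow the idea of \cite{saxce} of pushing a Frostman measure forward by a word with repeated letters. One repeated letter turns out to be enough.

\paragraph{}
Section~\ref{sec:approx} determines the possible sizes of approximate subgroups. In Section~\ref{sec:word} we construct the word, and in Section~\ref{sec:dim} we deduce the growth statements. Section~\ref{sec:examples} contains the examples for the second parts of Theorems~\ref{subgroups} and~\ref{triple}.

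\section{The size of approximate subgroups}\label{sec:approx}

\subsection{Notation and tools}

The group $G$ is connected, of dimension $d$, with Lie algebra $\g$ and a left-invariant Riemannian metric. We write $|g|$ for the distance from $g$ to $1$, $\Ball(x,\rho)$ for a closed ball, $X^{(\rho)}$ for the closed $\rho$-neighborhood of $X$, and $N(X,\rho)$ for the least number of balls of radius $\rho$ covering $X$. The quotient of $G$ by its radical, taken modulo its center, is a product $G_1\times\dots\times G_r$ of simple groups with trivial center. Both the projection to $G_i$ and its differential are denoted by $\pi_i$.

Let $\cA\subset\End\g$ be the linear span of $\Ad G$, and let $q=\dim\cA$. This is also the unital algebra generated by $\ad\g$. If $\g$ is simple, its centroid $\F$ is $\R$ or $\C$, and $\cA=\End_\F\g$ by the density theorem. If $\g$ is semisimple, $\cA$ is the direct sum of the algebras of the simple factors.

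In this section, implied constants depend only on $G$ and on the indicated subscripts. We let $U$ be a small symmetric exponential neighborhood of $1$, depending only on $G$, on which $\|\Ad g-1\|\leq1/4$. For small $v,w\in\g$, the group commutator satisfies
\begin{equation}\label{comm}
|[e^v,e^w]|\asymp|e^{\ad v}w-w|\asymp|[v,w]|.
\end{equation}

We use Ruzsa's inequalities for covering numbers \cite[\S6]{tao}. Their multiplicative constants depend on a compact set containing $X,Y,Z$, but their exponents do not.
\begin{itemize}
\item[(R1)] $N(XZ,\delta)N(Y,\delta)\ll N(XY,\delta)N(Y^{-1}Z,\delta)$.
\item[(R2)] If $N(XY,\delta)\leq KN(Y,\delta)$, then $X$ is covered by $O(K)$ left translates of $(YY^{-1})^{(O(\delta))}$.
\item[(R3)] If $N(X^3,\delta)\leq KN(X,\delta)$, then $N((X\cup X^{-1}\cup\{1\})^n,\delta)\ll_nK^{O(n)}N(X,\delta)$.
\end{itemize}

A set is \emph{$\rho$-away from subgroups} if it is not contained in $L^{(\rho)}$ for any proper closed connected subgroup $L$. A finite measure $\mu$ is \emph{$\alpha$-Frostman} if $\mu(\Ball(x,\rho))\ll_\mu\rho^\alpha$ for all $x$ and $\rho$.

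\begin{theorem}[He--de Saxcé {\cite[Theorem~1.2]{hs}}]\label{HS}
Let $G$ be perfect and $U$ small enough. For each $\theta>0$ there is $\epsilon>0$ such that, for small $\delta$, we have $N(B^3,\delta)\geq\delta^{-\epsilon}N(B,\delta)$ whenever $B\subset U$ satisfies:
\begin{enumerate}
\item $N(B,\delta)\leq\delta^{-d+\theta}$;
\item for every proper closed connected normal subgroup $L$ and every $\rho\geq\delta$, the image of $B$ in $G/L$ has $\rho$-covering number at least $\delta^\epsilon\rho^{-\theta}$;
\item $B$ is $\delta^\epsilon$-away from subgroups.
\end{enumerate}
\end{theorem}

\begin{theorem}[Benoist--de Saxcé \cite{bs}]\label{BS}
Let $G$ be perfect. There are $\alpha_0<d$ and $p\geq2$ such that $\mu^{*p}$ has a $C^1$ density for every compactly supported $\alpha_0$-Frostman measure $\mu$.
\end{theorem}

By Frostman's Lemma \cite[Chapter~8]{mattila}, $A^p$ then has nonempty interior if $A$ is analytic and $\dim_HA>\alpha_0$. We also need a quantitative consequence.

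\begin{lemma}\label{steinhaus}
Let $G$ be perfect. If $E\subset\Ball(1,2)$ has Haar measure $\omega>0$, then $E^p$ contains a ball of radius $\gg\omega^p$.
\end{lemma}
\begin{proof}
Let $f\in L^\infty(\Ball(1,2))$. The function $(f+t\mathbf 1_{\Ball(1,2)})^{*p}$ is polynomial in $t$ and is $C^1$ for all large $t$, by Theorem~\ref{BS}. So $f^{*p}$ is $C^1$. By polarization, the symmetrized $p$-fold convolution is a multilinear map on $L^\infty(\Ball(1,2))$ with values in $C^1$. It is separately continuous by the closed graph theorem, hence bounded, so that $\|f^{*p}\|_{C^1}\ll\|f\|_\infty^p$. For $f=\omega^{-1}\mathbf 1_E$, the function $f^{*p}$ is thus $O(\omega^{-p})$-Lipschitz. It has maximum $\gg1$ and vanishes outside $E^p$.
\end{proof}

\begin{definition}
A set $B\subset G$ is \emph{$\rho$-spanning} if every unit vector of $\g$ can be written $\sum\lambda_jw_j$, with $w_j\in\log(B\cap U)$ and $\sum|\lambda_j|\leq1/\rho$.
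\end{definition}

\begin{lemma}\label{away}
If $G$ is perfect, a $\rho$-spanning set is $c\rho$-away from subgroups, for some $c=c(G)>0$.
\end{lemma}
\begin{proof}
Suppose the set lies in $L^{(c\rho)}$, with $L$ proper, closed and connected. Moving each $w_j$ by $O(c\rho)$, we get small vectors $w_j'$ with $\exp w_j'\in L$. They still span $\g$ if $c$ is small. Each $\ad w_j'=\log\Ad\exp w_j'$ preserves the Lie algebra $\mathfrak l$ of $L$, so $\mathfrak l$ is an ideal. The nonzero perfect algebra $\g/\mathfrak l$ has a simple quotient, so $L\subset\ker\pi_i$ for some $i$. Then $\pi_iw_j'=0$ for all $j$, a contradiction.
\end{proof}

\begin{lemma}\label{algebra}
Let $G$ be simple and $\rho\leq1/2$. Let $B\subset\Ball(1,1)$ be $\rho$-spanning and contain $1$. There is a basis $e_1,\dots,e_q$ of $\cA$, taken from $\Ad(B^{dq})$, in which every $M\in\cA$ has coordinates of size at most $\rho^{-O(1)}\|M\|$. Moreover,
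\begin{equation}\label{bracket}
\max_j|[v,e_jw]|\geq\rho^{O(1)}|v||w|\qquad(v,w\in\g).
\end{equation}
\end{lemma}
\begin{proof}
Let $w\in\log U$. Write $\ad w=\log\Ad e^w$ as a Cauchy integral over $|z-1|=1/2$, and apply the Cayley--Hamilton theorem to the resolvent. This shows that $\ad w$ is a polynomial in $\Ad e^w$ of degree less than $d$, with bounded coefficients. Now $\cA$ is spanned by products of at most $q$ elements of $\ad\g$. Hence an element of norm $1$ in $\cA$ is a combination of elements of $\Ad(B^{dq})$ whose coefficients have absolute sum $O(\rho^{-q})$.

Choose $e_1,\dots,e_q$ in $\Ad(B^{dq})$ with determinant at least half the supremum. By Cramer's rule, all elements of $\Ad(B^{dq})$ have coordinates of size at most $2$, which gives the first assertion. Finally, $\cA w=\g$ for $w\neq0$, so by compactness $\sup_{\|M\|\leq1}|[v,Mw]|\gg|v||w|$. This gives (\ref{bracket}).
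\end{proof}

\subsection{Quadratic growth}

The aim of this subsection is the next proposition. It is essential that $C$ does not depend on $m$.

\begin{proposition}\label{quadratic}
Let $G$ be simple with trivial center. There is a constant $C$ such that for every integer $m\geq1$ there are $k$ and $\rho_0>0$ with the following property. Let $\rho\leq\rho_0$, and let $B\subset\Ball(1,1)$ be a symmetric $\rho$-spanning set containing $1$. Suppose that $B$ contains an element $g$ with $\rho\leq|g|\leq\rho^{1/4}$, and $n\geq2$ points that are $\rho$-separated. Then $B^k$ contains $n^{m^2}$ points that are $(\rho n^{-m})^{Cm}$-separated.
\end{proposition}

We begin with scalars. For $\Lambda\subset\C$, let $\langle\Lambda\rangle_k$ be the set of sums of at most $k$ terms $\pm x_1\cdots x_j$, with $0\leq j\leq k$ and $x_i\in\Lambda$. The proof below iterates the ``gap case'' of Guth, Katz and Zahl \cite{gkz}, which adapts an argument of Garaev \cite{garaev}.

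\begin{lemma}\label{pivot}
Let $\Lambda$ be a $\rho$-separated set of $n\geq2$ complex numbers of modulus at most $R$. For every $m\geq0$, there are a $\frac15\rho n^{-2m}$-separated set $Y$ of $n^m$ numbers of modulus at most $2mR$, and a number $z$ with $|z|\geq\rho^m$, such that $\{z\}\cup zY\subset\langle\Lambda\rangle_k$. Here $k$ depends only on $m$.
\end{lemma}
\begin{proof}
For $m=0$, take $Y=\{0\}$ and $z=1$. Given $Y$ and $z$ for some $m$, put $\eta=\frac15n^{-2m-2}$ and
$$Q=\Bigl\{\frac{y-y'}{x-x'}\ ;\ y,y'\in Y,\ x,x'\in\Lambda,\ x\neq x'\Bigr\}.$$
We claim that for some $\zeta\in Q$ and $e\in\{0,1\}$, the number $\xi=(\zeta+e)/2$ satisfies $|\xi|\leq2$ and $\dist(\xi,Q)\geq\eta$. Otherwise, since $0\in Q$, induction on the number of binary digits shows that every dyadic rational in $[0,1)$ is within $2\eta$ of $Q$. This is impossible, because $4\eta\card Q<1$.

Now take the set $Y+\xi\Lambda$. For $x\neq x'$ we have $|y-y'+\xi(x-x')|\geq\rho\eta$, so this set has the required cardinality and separation. Write $\zeta=(y_0-y_0')/(x_0-x_0')$ and $z'=2(x_0-x_0')z$. The identity
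$$z'(y+\xi x)=2(x_0-x_0')zy+\bigl(zy_0-zy_0'+e(x_0-x_0')z\bigr)x$$
completes the induction.
\end{proof}

We shall find scalars in $\cA$ by means of a central polynomial. We then return to the group by conjugating a very small element, as in \cite{bg,saxceproduct}.

\begin{proof}[Proof of Proposition~\ref{quadratic}]
The constants $C_1,C_2,\dots$ depend only on $G$. The integer $k$ also depends on $m$ and may increase from line to line. Put $\tau=\rho n^{-m}$. As $n\ll\rho^{-d}$, we have $\tau\geq\rho^{O_m(1)}$.

\smallskip\noindent\underline{A}. \emph{Small elements.}
Let $0<|g|\leq\rho^{1/4}$. By (\ref{comm}) and (\ref{bracket}), there is $b\in B^{dq}$ such that $g'=[g,bgb^{-1}]$ satisfies $|g|^{C_1}\leq|g'|\leq|g|^{3/2}$. Iterate from the given element of $B$, and stop at the first term of size at most $s$. We obtain:
\begin{equation}\label{ladder}
\text{if }\rho^{O_m(1)}\leq s\leq\rho,\text{ then }B^k\text{ contains some }g\text{ with }s^{C_1}\leq|g|\leq s.
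\end{equation}

\smallskip\noindent\underline{B}. \emph{Scalars.}
Let $R_k$ be the set of $\lambda\in\F$ such that $\lambda\,\mathrm{Id}$ is a sum of at most $k$ terms $\pm\Ad b$, with $b\in B^k$. For $k\geq2$, sums, differences and products of two elements of $R_k$ lie in $R_{k^2}$.

By the theorem of Formanek \cite{formanek} and Razmyslov \cite{razmyslov}, there is a multilinear noncommutative polynomial $P(X_1,\dots,X_l)$ with integer coefficients whose values on the matrix algebra $\cA$ are scalar and not all zero. The seminorm
$$M\mapsto\sup_{\|a_i\|\leq1}|P(a_0Ma_1,a_2,\dots,a_l)|$$
on $\cA$ is a norm, since its kernel is a proper two-sided ideal. Let the $a_i$ run through the basis of Lemma~\ref{algebra}. This gives $D=q^{l+1}$ real linear maps $\ell:\cA\to\F$ such that $\ell(\Ad B^j)\subset R_{j+O(1)}$ for all $j$, and
\begin{equation}\label{forms}
\rho^{O(1)}\|M\|\leq\max_\ell|\ell(M)|\ll\|M\|.
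\end{equation}
The $n$ given points have $\rho^{O(1)}$-separated images in $\F^D$ under $(\ell\circ\Ad)_\ell$. One of the coordinates therefore yields a $\rho^{C_2}$-separated set $\Lambda\subset R_{O(1)}$ with $n^{1/D}\leq\card\Lambda\leq n$.

\smallskip\noindent\underline{C}. \emph{Many scalars.}
Apply Lemma~\ref{pivot} to $\Lambda$, with $Dm$ in place of $m$. We get a $\tau^{C_3}$-separated set $Y$ of at least $n^m$ numbers of modulus $O_m(1)$, and $z$ with $|z|\geq\tau^{C_3m}$ and $zY\subset R_k$. Apply (\ref{ladder}) with $s=\tau^{C_3+1}$, and then (\ref{forms}) with $M=\Ad g-1$. This gives $\lambda\in R_k$ with $\tau^{C_4}\leq|\lambda|\ll\tau^{C_3+1}$. Consider
$$Z=z(Y+\lambda Y+\dots+\lambda^{m-1}Y)\subset R_k.$$
If two sequences of digits in $Y$ first differ at place $j$, the corresponding elements of $Z$ differ by at least $|z||\lambda|^j(\tau^{C_3}-O_m(|\lambda|))$. So $Z$ has at least $n^{m^2}$ elements and is $\tau^{C_5m}$-separated.

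\smallskip\noindent\underline{D}. \emph{Back to the group.}
Take $g=e^v$ from (\ref{ladder}) with $s=\tau^{C_5m+1}$. For $\zeta\in Z$, write $\zeta\,\mathrm{Id}=\sum\pm\Ad b_j$. With the same signs,
$$\prod_jb_jg^{\pm1}b_j^{-1}=\exp\bigl(\zeta v+O_m(|v|^2)\bigr).$$
These elements lie in $B^k$. Their mutual distances are $\gg\tau^{C_5m}|v|$, hence at least $\tau^{Cm}$.
\end{proof}

\subsection{Regular sets}

For $K\geq2$, a \emph{$K$-frame} is a family $M_1,\dots,M_q$ in $\Ad G$ such that $\|M_j^{\pm1}\|\leq K$ and every $M\in\cA$ can be written $\sum\lambda_jM_j$ with $\sum|\lambda_j|\leq K\|M\|$.

\begin{definition}
Let $\alpha\in[0,d]$, $K\geq2$ and $\delta\in(0,1)$. A symmetric set $B\subset U$ containing $1$ is \emph{$(\alpha,K)$-regular at scale $\delta$} if:
\begin{itemize}
\item[(a)] $N(B,\rho)\geq K^{-1}\rho^{-\alpha}$ for all $\rho\in[\delta,1]$;
\item[(b)] $N(B^3,\delta)\leq K\delta^{-\alpha}$;
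\item[(c)] there are a $K$-frame $(M_j)$ and vectors $v_1,\dots,v_r\in\g$ of norm at most $1$ such that, for all $i$ and $j$,
$$M_jv_i\in\log B\quad\text{and}\quad N\bigl(\pi_iB,\max(\delta,|\pi_iv_i|)\bigr)\leq K.$$
\end{itemize}
\end{definition}

Informally, (c) says that $B$ spans the $i$-th factor at every scale at which $\pi_iB$ has more than $K$ points. Nothing is assumed about the size of the individual projections.

\begin{theorem}\label{size}
Let $G$ be semisimple with trivial center. If there is an $(\alpha,K)$-regular set at scale $\delta$, then
$$\dist(\alpha,\cD(G))\ll\frac{\log K}{\log(1/\delta)}.$$
\end{theorem}

Fix such a set $B$, and give $G=G_1\times\dots\times G_r$ a product metric. For $I\subset\{1,\dots,r\}$, let $G_I=\prod_{i\in I}G_i$, with dimension $d_I\in\cD(G)$ and projection $\pi_I$. We take $U$ so small that the projections of $U^{4dq}$ lie in the neighborhoods required above for all the groups $G_I$. Put
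$$H=B^2,\quad\kappa=\log K,\quad T=\log(1/\delta),\quad f_I(t)=\log N(\pi_IH,e^{-t})\quad(0\leq t\leq T).$$
We write $f_i$ if $I=\{i\}$, and $f$ if $G_I=G$. Replacing $K$ by a fixed power, we may assume $\kappa$ large. We may also assume $T/\kappa$ large, the theorem being trivial otherwise.

By (a) and (b), $f(t)\geq\alpha t-\kappa$ and $f(T)\leq\alpha T+\kappa$. By (R3) and (R2), $B^n$ is covered by $K^{O_n(1)}$ translates of $H^{(O_n(\delta))}$. Hence
\begin{equation}\label{control}
\log N(\pi_IB^n,e^{-t})\leq f_I(t)+O_n(\kappa)\qquad(0\leq t\leq T).
\end{equation}
Condition (c) has two consequences:
\begin{gather}
f_i(t)\geq3\kappa\ \Longrightarrow\ |\pi_iv_i|\geq e^{-t},\label{vlarge}\\
|\pi_iv_i|\geq\rho\text{ for all }i\in I\ \Longrightarrow\ \pi_IB\text{ is }K^{-2}\rho\text{-spanning in }G_I.\label{span}
\end{gather}
The first holds because $N(\pi_iH,\rho)\ll N(\pi_iB,\rho)^2$. For the second, note that a unit vector of $\g_i$ has the form $Mv_i$ with $M\in\cA$ and $\|M\|\ll|\pi_iv_i|^{-1}$, and expand $M$ in the frame.

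\begin{lemma}\label{profile}
There is $C_0=C_0(G)\geq1$ such that, if $m\geq1$ is an integer, $C_0mt\leq T$ and $0\leq h\leq\min(f_i(t),t/m)$, then
$$f_i(C_0mt)\geq m^2h-O_m(\kappa).$$
\end{lemma}
\begin{proof}
We may assume that $h/\kappa$ is large in terms of $m$. Choose $n=\lceil e^h\rceil$ points of $\pi_iH$ that are $e^{-t}$-separated. Let $s$ be the least of their mutual distances and of $|\pi_iv_i|$. By (\ref{vlarge}) and a volume count, $e^{-t}\leq s\ll n^{-1/d}$. In particular, $s$ is less than a large negative power of $K$.

By (\ref{span}), the set $\pi_iB^4$ is $s^2$-spanning. It contains an element $g$ with $K^{-2}s\leq|g|\leq K^2s$, namely $\exp\pi_iM_1v_i$ or a quotient of two of the chosen points. So Proposition~\ref{quadratic} applies with $\rho=s^2$. As $\rho n^{-m}\geq e^{-4t}$, the lemma follows from (\ref{control}).
\end{proof}

\begin{lemma}\label{filling}
For each $\theta\in(0,\frac1{2C_0}]$ there is $L\geq3/\theta$, depending only on $G$ and $\theta$, with the following property. If $L\kappa\leq t\leq T/L$ and $f_i(t)\geq\theta t$ for all $i\in I$, then $f_I(s)\geq(d_I-\theta)s$ for all $s\in[Lt,T]$.
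\end{lemma}
\begin{proof}
Assume $I\neq\emptyset$. Let $m=\lceil1/\theta\rceil$ and $i\in I$. For $L$ large, Lemma~\ref{profile} with $h=t/m$ gives $f_i(C_0mt)\geq mt/2\geq\theta C_0mt$. We may repeat this as long as the scale stays below $T$. By monotonicity, $f_i(s)\geq\theta's$ on $[t,T]$, where $\theta'=\theta/(C_0m)$. Thus $f_i(s)\geq\theta'(s-t)$ on $[0,T]$.

Let $s\in[Lt,T]$, and consider Theorem~\ref{HS} for $\pi_IH\subset G_I$, with parameter $\theta'$, at scale $e^{-s}$. If $L$ is large, its second hypothesis holds by what we have just shown. The third holds by (\ref{vlarge}), (\ref{span}) and Lemma~\ref{away}. The conclusion fails by (\ref{control}). So the first hypothesis fails, that is, $f_I(s)>(d_I-\theta')s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{size}]
Let $p$ be such that Lemma~\ref{steinhaus} holds in all the groups $G_I$. Put $\theta=\min(\frac1{2C_0},\frac1{10r},\frac1{4p})$, take $L$ from Lemma~\ref{filling}, and let $t_0=L\kappa$. Define
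$$I=\{i\ ;\ f_i(t_0)\geq\theta t_0\},\qquad J=\{1,\dots,r\}\setminus I,\qquad\sigma=\alpha-d_I.$$
We shall prove that $|\sigma|\ll\kappa/T$. From $\alpha t_0-\kappa\leq f(t_0)\leq(d_I+r\theta)t_0+O(1)$, we already get $\sigma\leq1/3$.

\smallskip\noindent\underline{A}. \emph{The projection to $G_I$ is almost full.}
Let $\Delta=\max(0,d_IT-f_I(T))$. By Lemma~\ref{filling}, $\Delta\leq\theta T$, so $s=p\Delta+Lt_0$ lies in $[Lt_0,T]$. The set $E=(\pi_IH)^{(\delta)}$ has measure $\gg e^{-\Delta}$, so $E^p$ contains a ball of radius $e^{-s}$. This ball has $\gg e^{f_I(s)}$ disjoint left translates by elements of $\pi_IH$. By (\ref{control}) and Lemma~\ref{filling},
$$f_I(T)+O(\kappa)\geq f_I(s)+d_I(T-s)\geq d_IT-\theta s.$$
Hence $\Delta\leq\Delta/4+O(\kappa)$, that is, $\Delta\ll\kappa$. It follows that $\sigma\geq-O(\kappa/T)$, and that
\begin{equation}\label{full}
f_i(s)\geq d_is-O(\kappa)\qquad(i\in I,\ 0\leq s\leq T).
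\end{equation}
Moreover, $E^{-p}E^p$ contains a ball of radius $K^{-C}$ about $1$, with $C=O(1)$. Therefore
\begin{equation}\label{lift}
\text{every }g\in G_I\text{ with }|g|\leq K^{-C}\text{ is within }O(\delta)\text{ of }\pi_IH^{2p}.
\end{equation}
From now on we assume $\sigma>0$, so that $J\neq\emptyset$.

\smallskip\noindent\underline{B}. \emph{The other factors grow quadratically.}
Let $m$ be a large integer, to be chosen in terms of $G$ only. We assume $T/\kappa$ large in terms of $m$, and put
$$t=\frac{T}{C_0Lm},\qquad F=\max_{j\in J}f_j(t).$$
We claim that $F<t/m$. Otherwise Lemma~\ref{profile} gives $f_j(T/L)\geq\theta T/L$ for some $j\in J$. By (\ref{full}), Lemma~\ref{filling} then applies to $I\cup\{j\}$ at the scale $T/L$. It yields $f(T)\geq(d_I+1-\theta)T$, contradicting $\sigma\leq1/3$.

We can therefore take $h=F$ in Lemma~\ref{profile}. Using also $\alpha t-\kappa\leq f(t)\leq d_It+rF+O(1)$, we find
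\begin{equation}\label{gain}
f_J(T)\geq m^2F-O_m(\kappa)\qquad\text{and}\qquad rF\geq\sigma t-O(\kappa).
\end{equation}

\smallskip\noindent\underline{C}. \emph{Separating $G_I$ from $G_J$ has a linear cost.}
We show that for some $k=k(m)$, the $O_m(\delta)$-neighborhood of $B^k$ contains a ball $W$ of the subgroup $G_I$, of radius $e^{-O(m(F+\kappa))}$. It is enough to treat each $G_i$, $i\in I$, separately.

By (\ref{full}), $\pi_iH$ contains more than $e^{f_J(t)}$ points that are $\rho$-separated, for some $\rho=e^{-rF}K^{-O(1)}\geq\delta$. The pigeonhole principle gives $h\in H^2$ with
$$|\pi_ih|\geq\rho\qquad\text{and}\qquad|\pi_Jh|\leq2e^{-t}.$$
By (\ref{vlarge}) at $t_0$ and (\ref{span}), the set $\pi_iB$ is $K^{-O(1)}$-spanning. Put $h_1=h$ and $h_{n+1}=[h_n,b_nhb_n^{-1}]$. By (\ref{comm}) and (\ref{bracket}), we can choose $b_n\in B^{dq}$ so that
$$|\pi_ih_{n+1}|\geq K^{-O(1)}\rho\,|\pi_ih_n|,\qquad|\pi_Jh_{n+1}|\ll e^{-t}|\pi_Jh_n|.$$
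For $n=\lceil2T/t\rceil=O(m)$, we get $|\pi_Jh_n|\leq\delta$, while $g=\pi_ih_n$ satisfies $|g|\geq\eta$ for some $\eta=e^{-O(m(F+\kappa))}\leq1/K$.

Choose a unit vector $X\in\g_i$ such that $Y=X-(\Ad g)X$ has norm $\gg\eta$. The curve $\gamma(s)=[e^{sX},g]$ lies in $G_i$, and $\gamma'(0)=Y$. For $|s|\leq K^{-C}$, (\ref{lift}) provides $x\in H^{2p}$ with $\pi_Ix$ within $O(\delta)$ of $e^{sX}$. Then $[x,h_n]$ is within $O_m(\delta)$ of $\gamma(s)$. Indeed, in each factor other than $G_i$, one of $x$ and $h_n$ is within $O(\delta)$ of $1$.

By Lemma~\ref{algebra}, there are $c_1,\dots,c_{d_i}\in B^{dq}$ such that the vectors $(\Ad c_l)Y$ have determinant at least $\eta^{O(1)}$ in absolute value. The map
$$(s_l)\mapsto\prod_lc_l\gamma(s_l)c_l^{-1}\in G_i\qquad(|s_l|\leq K^{-C})$$
has these vectors as partial derivatives at $0$, and its $C^2$ norm is $O(1)$. By the inverse function theorem, its image contains a ball of radius $\eta^{O(1)}$ about $1$, as required.

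\smallskip\noindent\underline{D}. \emph{Conclusion.}
Since $W\subset G_I$, we have $N(B^{k+2},\delta)\gg_mN(W,\delta)N(\pi_JH,\delta)$. With (\ref{control}) and (\ref{gain}), this gives
$$\alpha T\geq d_IT-O(mF)+m^2F-O_m(\kappa).$$
For $m$ large, it follows that
$$\sigma T\geq\frac{m^2F}2-O_m(\kappa)\geq\frac{m}{2rC_0L}\,\sigma T-O_m(\kappa).$$
Fixing such an $m\geq4rC_0L$, we obtain $\sigma T\ll\kappa$.
\end{proof}

\section{A word with one repeated letter}\label{sec:word}

In this section $G$ is perfect, and $A$ is a set that contains $1$ and generates a dense subgroup.

\subsection{Choosing the word}

Given $a_1,\dots,a_q\in G$, define for $u\in G$ and $y=(y_1,\dots,y_q)\in G^{\times q}$
$$w(u,y)=a_1uy_1\,a_2uy_2\cdots a_quy_q,\qquad g_j(u,y)=a_1uy_1\cdots a_{j-1}uy_{j-1}a_j.$$
Thus $g_j$ is the prefix that precedes the $j$-th occurrence of $u$. In the right trivialization, the derivative of $w$ with respect to $u$ is $\sum_j\Ad g_j$. We choose the $a_j$ by a linear version of escape from subvarieties \cite{emo}.

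\begin{lemma}\label{constants}
There is $s=s(G)$ such that, for every $z\in G$, one can choose $a_1,\dots,a_q\in A^s$ so that at the point $u=y_1=\dots=y_q=z$ the operators $\Ad g_j$ form a basis of $\cA$ and have an invertible sum.
\end{lemma}
\begin{proof}
Each of the two conditions is the nonvanishing of a determinant. Neither determinant vanishes identically in $(a_j)$, because $(a_j)\mapsto(g_j)$ is a bijection of $G^{\times q}$. By analyticity, their product does not vanish identically. In each variable, this product lies in the space $\cP$ of functions on $G$ that are polynomials of degree at most $D(G)$ in the entries of $\Ad g$. So it suffices to show that a nonzero element of $\cP$ cannot vanish on $A^s$, where $s=\dim\cP$. The variables can then be moved into $A^s$ one at a time.

Let $\cP_j$ be the subspace of functions vanishing on $A^j$. These subspaces decrease, so $\cP_j=\cP_{j+1}$ for some $j\leq s$. Then $\cP_j$ is stable under right translation by $A$. Being finite-dimensional, it is stable under the closed group generated by $A$, which is $G$. Its elements vanish at $1$, so $\cP_j=0$.
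\end{proof}

Fix $z$ and the $a_j$, and choose a compact neighborhood $O$ of $z$ so small that the following hold, uniformly for $u,u',y_j\in O$.
\begin{itemize}
\item The $\Ad g_j(u,y)$ form a $K$-frame for all large $K$.
\item The map $u\mapsto w(u,y)$ is bi-Lipschitz on $O$.
\item The vector $v=\log(u'u^{-1})$ has norm at most $1$, and $(\Ad g_j(u,y))v\in\log U$.
\item $w_1w_2^{-1}\in U$ for any two values $w_1,w_2$ of $w$.
\end{itemize}

\begin{proposition}\label{trap}
Let $\mu$ be an $\alpha$-Frostman probability measure on $O$, and let $\nu=w_*\mu^{\otimes(q+1)}$. Let $K$ be large in terms of $\mu$, $O$ and the $a_j$. Suppose that a Borel set $X$ satisfies
$$N(X,\delta)\leq K\delta^{-\alpha}\qquad\text{and}\qquad\mu*\nu(X)\geq1/K.$$
Then there are an $(\alpha,K^C)$-regular set $B$ at scale $\delta$ and $g\in G$ such that $\nu(Bg)\geq K^{-C}$. The constant $C$ depends only on $G$.
\end{proposition}

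\subsection{Constructing a regular set}

In the proof, multiplicative constants may depend on $\mu$, $O$ and the $a_j$, and are absorbed into $K$. Exponents depend only on $G$. Call a set \emph{small} if its $\delta$-covering number is at most $K^{O(1)}\delta^{-\alpha}$, and \emph{large} if it is at least $K^{-O(1)}\delta^{-\alpha}$.

We need Tao's version of the Balog--Szemerédi--Gowers theorem \cite[Theorem~6.10]{tao}, in the following form. Let $X_1,X_2$ be small subsets of a fixed compact set. Suppose that $\Gamma\subset X_1\times X_2$ has $N(\Gamma,\delta)\geq K^{-O(1)}\delta^{-2\alpha}$, and that $\{x_1x_2\,;\,(x_1,x_2)\in\Gamma\}$ is small. Then there is a small symmetric set $\widetilde H$ such that $\widetilde H^2$ is covered by $K^{O(1)}$ left translates of $\widetilde H$, and $X_2\cap\widetilde Hg$ is large for some $g$.

\begin{proof}[Proof of Proposition~\ref{trap}]
\underline{A}. The last letter of $w$ occurs only once, so $\nu$ is $\alpha$-Frostman. Partition the supports of $\mu$ and $\nu$ into cells of diameter at most $\delta$, so that each ball of radius $\delta$ meets $O(1)$ cells. Call a cell heavy if its mass is at least $K^{-3}\delta^\alpha$. There are at most $K^3\delta^{-\alpha}$ heavy cells for each measure.

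For fixed $x$, each of the sets $x^{-1}X$ and $Xx^{-1}$ meets $O(K\delta^{-\alpha})$ cells. Hence the cells that are not heavy contribute $O(K^{-2})$ to $\mu*\nu(X)$. It follows that $\gg K^{-1}\delta^{-2\alpha}$ pairs of heavy cells have a product meeting $X$. Choose a point in each heavy cell and apply Tao's theorem. Let $Y$ be the closure of the union of the cells of $\nu$ whose chosen point is in $\widetilde Hg$, and put $B_0=YY^{-1}\subset U$. Then $\nu(Y)\geq K^{-O(1)}$, and every bounded power of $B_0$ is small. Since $\nu$ is $\alpha$-Frostman,
\begin{equation}\label{conda}
N(B_0,\rho)\gg N(Y,\rho)\geq K^{-O(1)}\rho^{-\alpha}\qquad(0<\rho\leq1).
\end{equation}

\smallskip\noindent\underline{B}. Let $\omega=\nu(Y)$, and let $\Omega$ be the set of triples $(u,u',y)\in O^{\times(q+2)}$ with $w(u,y)\in Y$ and $w(u',y)\in Y$. By the Cauchy--Schwarz inequality, $\mu^{\otimes(q+2)}(\Omega)\geq\omega^2$. For a triple in $\Omega$, let $Y_j$ be the set of elements that can be substituted for $y_j$ without leaving $\Omega$. Call the triple good if $\mu(Y_j)\geq\omega^2/(2q)$ for all $j$. By Fubini's theorem, the other triples of $\Omega$ have measure at most $\omega^2/2$. So we can fix $(u,y)$ such that
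$$Z=\{u'\ ;\ (u,u',y)\text{ is good}\}$$
has $\mu(Z)\geq\omega^2/2$. In particular, $Z$ is large. Put $M_j=\Ad g_j(u,y)$.

\smallskip\noindent\underline{C}. Let $u'=e^vu\in Z$. Consider the prefixes $P_j=g_j(u,y)u$ and $P_j'=g_j(u',y)u'$ that precede $y_j$. Put $t_j=P_j'P_j^{-1}$ and $t_0=1$. Since $t_{j-1}^{-1}P_j'=g_j(u,y)u'$, we have
\begin{equation}\label{telescope}
t_{j-1}^{-1}t_j=\exp M_jv.
\end{equation}
Letting $y_j$ vary in $Y_j$, we see that $B_0$ contains both $P_jY_jY_j^{-1}P_j^{-1}$ and $P_j'Y_jY_j^{-1}P_j'^{-1}$. The first of these sets, say $D$, is large and symmetric, and the second is $t_jDt_j^{-1}$. By (R1),
$$N(B_0t_jB_0,\delta)N(D,\delta)\ll N(B_0t_jD,\delta)N(DB_0,\delta)\ll N(B_0^2,\delta)^2.$$
So $B_0t_jB_0$ is small, and so is its inverse $B_0t_j^{-1}B_0$.

By (R1) again, $X_1X_2$ is small whenever $X_1B_0$ and $B_0X_2$ are. Thus, if $B_0tB_0$ is small, so is $B_0tB_0^2$. Induction then shows that $B_0s_1B_0s_2\cdots s_nB_0$ is small for $n=O(1)$, provided each $B_0s_lB_0$ is small.

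\smallskip\noindent\underline{D}. For each $i\leq r$, choose $v_i\in\log(Zu^{-1})$ with $|\pi_iv_i|$ at least half the supremum over this set. Define
$$B=B_0\cup\{\exp(\pm M_jv_i)\ ;\ i\leq r,\ j\leq q\}.$$
Condition (a) follows from (\ref{conda}), and $\nu(Bg)\geq\nu(Y)$ for $g\in Y$. By (\ref{telescope}), $B^3$ lies in a union of $O(1)$ products of the kind considered at the end of step C. This gives (b).

For (c), let $D'=w(Z,y)w(u,y)^{-1}\subset B_0$. This set is large, because $w$ is bi-Lipschitz in $u$. As $BD'$ is small, (R2) shows that $B$ is covered by $K^{O(1)}$ translates of $(D'D'^{-1})^{(O(\delta))}$. Finally, $\pi_iw(u',y)$ is a Lipschitz function of $\pi_iu'$, so $\pi_iD'$ has diameter $O(|\pi_iv_i|)$. Hence $N(\pi_iB,\max(\delta,|\pi_iv_i|))\leq K^{O(1)}$.
\end{proof}

\section{Growth of dimension}\label{sec:dim}

The set $A^k$ contains a translate of $A^j$ for each $j\leq k$. So adding $1$ to $A$ does not change $\dim_HA^k$, and we assume $1\in A$ whenever we estimate this dimension. We use the following standard observation.

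\begin{lemma}\label{mass}
Let $\lambda$ be a probability measure and $\beta,\eta>0$. Suppose that for all small $\delta$, every Borel set $X$ with $N(X,\delta)\leq\delta^{-\beta}$ has $\lambda(X)\leq\delta^\eta$. Then $\dim_H\supp\lambda\geq\beta$.
\end{lemma}
\begin{proof}
Otherwise, for every $n_0$, the support is covered by balls of radii $\rho_l\leq2^{-n_0}$ with $\sum(2\rho_l)^\beta\leq1$. At most $2^{n\beta}$ of them have radius in $(2^{-n-1},2^{-n}]$. Hence $1\leq\sum_{n\geq n_0}2^{-n\eta}$, which is false for large $n_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
The covering $G\to\Ad G$ preserves Hausdorff dimension, so we may assume that $G$ has trivial center. Let $0<\alpha<\dim_HA$ with $\alpha\notin\cD(G)$. Let $\mu$ be an $\alpha$-Frostman probability measure with compact support in $A$. Pick $z\in\supp\mu$, choose $w$ and $O$ as in Section~\ref{sec:word}, and replace $\mu$ by its normalized restriction to $O$. Then $\mu*\nu$ is supported in $A^k$, with $k=1+q(s+2)$.

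Put $\eta=\epsilon\dist(\alpha,\cD(G))$ and $K=\delta^{-\eta}$. If $\epsilon$ is small in terms of $G$, Theorem~\ref{size} shows that there is no $(\alpha,K^C)$-regular set at scale $\delta$. By Proposition~\ref{trap}, the measure $\mu*\nu$ satisfies the assumption of Lemma~\ref{mass} with $\beta=\alpha+\eta$. Thus $\dim_HA^k\geq\alpha+\eta$, and we let $\alpha$ tend to $\dim_HA$.
\end{proof}

A sub-semigroup contains its powers, so the first part of Theorem~\ref{subgroups} follows.

\begin{proof}[Proof of Corollary~\ref{doubling}]
Take $\alpha_0$ and $p$ from Theorem~\ref{BS}, and let $c=1-\alpha_0/d$. For $\alpha\leq\alpha_0$ we have $\dist(\alpha,\{0,d\})\geq c\alpha$. With $k$ and $\epsilon$ from Theorem~\ref{growth}, choose $n$ such that $(1+c\epsilon)^n\geq2$. Iterating that theorem, we find that either $\dim_HA^{k^n}\geq2\dim_HA$ or $\dim_HA^{k^n}>\alpha_0$. So the exponent $pk^n$ has the required property.
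\end{proof}

\begin{proof}[Proof of Theorem~\ref{perfect}]
Apply Corollary~\ref{doubling} $O(\log(2/\sigma))$ times in each $G_i$. After replacing $A$ by a power of exponent at most $(2/\sigma)^{O(1)}$, we have $\dim_H\pi_iA>1$ for all $i$. By Theorem~\ref{BS}, it is now enough to find $k$ and $\epsilon>0$, depending only on $G$, such that every such set with $\dim_HA\leq\alpha_0$ satisfies $\dim_HA^k\geq\dim_HA+\epsilon$.

Let $0<\alpha<\dim_HA$, and let $\mu_0$ be an $\alpha$-Frostman probability measure with compact support in $A$. For each $i$, Frostman's Lemma and the Jankov--von Neumann selection theorem give a probability measure $\mu_i$ with compact support in $A$ whose image in $G_i$ is $1$-Frostman. The measure $\mu=\mu_0*\dots*\mu_r$ on $A^{r+1}$ is $\alpha$-Frostman, and all its projections are $1$-Frostman. Localize $\mu$ and define $\nu$ as before. The projections of $\nu$ are also $1$-Frostman.

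Let $K=\delta^{-\epsilon}$. By Lemma~\ref{mass}, it suffices to show that the set $B$ of Proposition~\ref{trap} cannot exist when $\epsilon$ is small in terms of $G$ and $\delta$ is small. From $\nu(Bg)\geq K^{-C}$ we get
\begin{equation}\label{proj}
N(\pi_iB,\rho)\geq K^{-O(1)}\rho^{-1}\qquad(\rho>0).
\end{equation}
Condition (c) then forces $|\pi_iv_i|\geq K^{-O(1)}$ for all $i$.

For arbitrary $x_1,\dots,x_r\in\g$, the image of the linear map $(N_i)\mapsto\sum N_ix_i$ from $\cA^{\times r}$ to $\g$ is an ideal. If no $\pi_ix_i$ vanishes, this ideal is $\g$, because $\g$ is perfect. By \L ojasiewicz's inequality, the sum of the squares of the $d\times d$ minors of the map is therefore $\gg\prod|\pi_ix_i|^{O(1)}$ for $|x_i|\leq1$. Taking $x_i=v_i$ and expanding in the frame, we see that $B$ is $K^{-O(1)}$-spanning. By Lemma~\ref{away}, it is $K^{-O(1)}$-away from subgroups.

Every proper closed connected normal subgroup lies in some $\ker\pi_i$. Hence (b) and (\ref{proj}) give the other two hypotheses of Theorem~\ref{HS}, with $\theta=\min(1,\frac{d-\alpha_0}2)$. For small $\epsilon$, the conclusion of that theorem contradicts (a) and (b).
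\end{proof}

\begin{proof}[Proof of Theorem~\ref{triple}, first part]
Again we may assume that $G$ has trivial center. Let $0<\alpha<\ldim A$ with $\alpha\notin\cD(G)$, and put $K=\delta^{-\epsilon\dist(\alpha,\cD(G))}$. Suppose that $N(A^3,\delta)\leq K\delta^{-\alpha}$ for arbitrarily small $\delta$.

Let $\bar A=A\cup A^{-1}\cup\{1\}$. Lemma~\ref{constants} with $z=1$ gives $g_j\in\bar A^{qs}$ such that the $M_j=\Ad g_j$ form a basis of $\cA$. If $\pi_iA$ is finite, put $v_i=0$. Otherwise, as $A$ is bounded, it contains arbitrarily close points $a,a'$ with $\pi_ia\neq\pi_ia'$. In that case fix $v_i=\log(a^{-1}a')$ so small that $|v_i|\leq1$ and $M_jv_i\in\log U$ for all $j$.

The set $B=\bar A^{2qs+2}\cap U$ does not depend on $\delta$. It satisfies (a) and (c) as soon as $K$ is large. By (R3), it satisfies (b) with $K^{O(1)}$ in place of $K$. For $\epsilon$ small in terms of $G$, this contradicts Theorem~\ref{size}. It remains to let $\alpha$ tend to $\ldim A$.
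\end{proof}

\section{Two constructions}\label{sec:examples}

\subsection{A set that does not grow}

Different parts of a product set may be covered at different scales when one computes its Hausdorff dimension. This is the source of the following example.

\begin{proof}[Proof of Theorem~\ref{triple}, second part]
Let $S$ be the set of elementary matrices $1+e_{ij}$, $i\neq j$. The traceless diagonal matrices form a space of dimension $n-1$, on which commuting with an element of $S$ is one linear condition. So there are nonzero traceless diagonal matrices $X_1,\dots,X_M$ such that any family of at most $n-2$ elements of $S$ commutes with one of them. Rescale them so that some linear form $\psi$ takes the value $1$ on each, and extend the sequence $(X_j)$ periodically.

Let $D_j$ be the set of integers in $(j!,\alpha(j+1)!]$, and put
$$E=\Bigl\{\sum_j\sum_{l\in D_j}x_l2^{-l}X_j\ ;\ x_l\in\{0,1\}\Bigr\},\qquad A=S\cup\exp E.$$
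The set $\psi(E)$ consists of the numbers whose binary digits are supported on $\bigcup D_j$. This set of places has lower density $\alpha$, so $\dim_HA\geq\dim_H\psi(E)=\alpha$. The closed group generated by $A$ is not discrete and contains $SL(n,\Z)$. Its Lie algebra is a nonzero ideal by Zariski density, so this group is $SL(n,\R)$.

The set $A^n$ is a finite union of products $\Pi$ of $n$ factors, each equal to $\exp E$ or to a single element of $S$. Fix a product $\Pi$ involving $\exp E$. At most $n-2$ elements of $S$ stand between its first and last factors $\exp E$, and for infinitely many $j$ they all commute with $X_j$. For such $j$, let $\delta=2^{-(j+1)!}$. Every element of $E$ has the form $x+tX_j+O(\delta)$, where $x$ takes at most $2^{j!}$ values and $t\in[0,1]\cap2^{-\lfloor\alpha(j+1)!\rfloor}\Z$. In $\Pi$, the factors $\exp tX_j$ can be collected into one. Hence
$$N(\Pi,\delta)\ll2^{n\,j!}\delta^{-\alpha}=\delta^{-\alpha-o(1)}.$$
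Thus $\dim_H\Pi\leq\alpha$, and so $\dim_HA^n=\dim_HA=\alpha$.
\end{proof}

\subsection{Subgroups of fractional dimension}

In the spirit of \cite{ev}, we build an additive group of prescribed dimension from digit expansions. Here it must also be invariant under a countable group of linear maps.

\begin{proof}[Proof of Theorem~\ref{subgroups}, second part]
As $\g$ is not semisimple, it has a nonzero abelian ideal $\mathfrak a\simeq\R^e$. Let $\Lambda$ be a countable dense subgroup of $G$. List the restrictions to $\mathfrak a$ of the maps $\pm\Ad\lambda$, $\lambda\in\Lambda$, as $M_1,M_2,\dots$, each appearing infinitely often. For $X\subset\mathfrak a$, write $\Sigma_nX=M_1X+\dots+M_nX$.

For each $n$, there is a finite set $\Phi_n\subset\mathfrak a$, containing $0$ and at least one other point, such that
$$\card\Sigma_n\Phi_n\leq(\card\Phi_n)^{1+1/n}.$$
Indeed, let $W_D$ be the subgroup of $\R$ generated by the monomials of degree at most $D$ in the entries of $M_1,\dots,M_n$. Its rank grows at most polynomially, so $\rk W_{D+1}\leq(1+\frac1{2n})\rk W_D$ for some $D$. Let $\Phi_n$ be a box of side $P$ in the free abelian group $W_D^{\times e}$. Then $\Sigma_n\Phi_n$ lies in a box of side $O_n(P)$ in $W_{D+1}^{\times e}$, and it suffices to take $P$ large.

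Let $n(l)\to\infty$ so slowly that the cardinality, the diameter and the least mutual distance of $\Phi_{n(l)}$ are all $e^{o(l)}$. Put $N_l=\prod_{j\leq l}\card\Phi_{n(j)}\geq2^l$ and $\rho_l=N_l^{-1/\alpha}$. With $\theta_l$ independent and uniform in $[1,2]$, define the compact set
$$E=\Bigl\{\sum_l\theta_l\rho_lx_l\ ;\ x_l\in\Phi_{n(l)}\Bigr\}.$$
For fixed $n$, the set $\Sigma_nE$ is covered by $N_l^{1+o(1)}$ balls of radius $\rho_l^{1-o(1)}$, so its dimension is at most $\alpha$.

For the lower bound, choose the digits $x_l$ independently and uniformly, and let $\beta<\alpha$. Two independent sequences of digits first differ at place $l$ with probability at most $1/N_{l-1}$. In that case, integration over $\theta_l$ shows that the expectation of the $(-\beta)$-th power of the distance between the two points is at most $\rho_l^{-\beta}e^{o(l)}$, since $\beta<1$. The expected $\beta$-energy of the resulting measure on $E$ is thus at most $\sum_lN_l^{\beta/\alpha-1}e^{o(l)}<\infty$. We may therefore fix $(\theta_l)$ so that $\dim_HE\geq\alpha$.

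The union $V=\bigcup_n\Sigma_nE$ contains $E$, and is a $\sigma$-compact, $\Ad\Lambda$-invariant subgroup of $\mathfrak a$ of dimension $\alpha$. On $\mathfrak a$, the exponential map is a homomorphism and an immersion. Hence $\Lambda\exp V$ is a dense $\sigma$-compact subgroup of $G$ of dimension $\alpha$.
\end{proof}

\end{document}
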